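\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{\textbf{An integral test for interior estimates\\ for concave Hessian equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

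\begin{document}
\maketitle

\begin{abstract}
We give an integral test for interior Hessian estimates that applies to every concave Hessian equation, in all dimensions and on arbitrary Riemannian manifolds. The test measures how fast the level set of the operator approaches its asymptotic cylinders. If the integral diverges uniformly on bounded parts of these cylinders, the estimate holds. If it converges at one point, there is a counterexample. We deduce necessary and sufficient conditions for four large classes of equations. The proof builds a Pogorelov cutoff from iterated sup-convolutions of the solution and uses no algebraic structure of the operator.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and $\one=(1,\dots,1)$. We call $\E\subsetneq\R^n$ an \emph{elliptic set} if it is the closure of a nonempty open convex set, is invariant under permutations of the coordinates, and has a smooth boundary $\Sigma$ whose inner normal has positive components at every point. On a Riemannian manifold $(M^n,g)$ we study the equation
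\begin{equation}\label{eq:main}
 \lambda\bigl(\nabla^2u+\chi(x,u)\bigr)\in\psi(x,u)\,\Sigma .
\end{equation}
Here $\lambda$ denotes the eigenvalues with respect to $g$, $\chi$ is a smooth symmetric $2$-tensor, and $\psi$ is smooth and positive.

If $f$ is a concave elliptic symmetric function on a cone $\Gamma$, as in Caffarelli--Nirenberg--Spruck \cite{CNS}, and $\sup_{\partial\Gamma}f<1<\sup_\Gamma f$, then $\{f\ge1\}$ is an elliptic set. For $\chi=0$ and $\psi=1$, \eqref{eq:main} is then $f(\lambda(\nabla^2u))=1$. If $f$ is homogeneous of degree one, \eqref{eq:main} is $f(\lambda(\nabla^2u+\chi))=\psi$.

We say that $\E$ \emph{has interior estimates} if, for all $M,g,\chi,\psi$, all open sets $\Omega'\Subset\Omega\Subset M$ and all $K\ge1$, there is a constant $C$ such that every solution $u\in C^4(\Omega)$ of \eqref{eq:main} satisfies
\begin{equation}\label{eq:estimate}
 \sup_\Omega\,(|u|+|\nabla u|)\le K
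 \quad\Longrightarrow\quad
 \sup_{\Omega'}|\nabla^2u|\le C .
\end{equation}

In Euclidean space, such bounds have mostly been studied one equation at a time. Heinz \cite{Heinz} proved the estimate for the planar Monge--Amp\`ere equation, and Pogorelov \cite{Pog} and Urbas \cite{Urbas} showed that it fails for $\sigma_k$ when $k\ge3$. For $\sigma_2=1$ it is due to Warren--Yuan \cite{WarrenYuan} when $n=3$, to Shankar--Yuan \cite{SY} when $n=4$, and to Li--Wu \cite{LW1} for all $n$; see \cite{CZZ} for variable right-hand sides. Wang--Yuan \cite{WangYuan} proved it for special Lagrangian equations of critical and supercritical phase. For $\sigma_k/\sigma_l$, Lu \cite{Lu} found counterexamples when $k-l\ge3$. After work on convex and semiconvex solutions (see \cite{Lu,DZ}), Qiu--Yan \cite{QY} settled the constant equation with $k-l\le2$. Li--Wu \cite{LW2} gave a second proof, based on the inequality $(1+\lambda_i^2)f_i\ge c\sum_jf_j$, and extended it to a class of general Hessian equations.

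One would like to know which property of $\Sigma$ separates the positive results from the counterexamples. We show that it is the rate at which $\Sigma$ approaches its asymptotic cylinders.

For $1\le d\le n-1$, let $\E_d\subset\R^d$ be the closure of the projection of $\E$ onto the last $d$ coordinates. The hypersurface $\Sigma$ approaches the cylinder $\R^{n-d}\times\partial\E_d$ without meeting it. For $\mu\in\partial\E_d$, $L\ge1$ and $r>0$, put
\begin{align}
 T_{\mu,L}(r)&=\inf\Bigl\{t\ge0:\ \bigl(t,\underbrace{L/r,\dots,L/r}_{n-d-1},\,\mu+r\one\bigr)\in\E\Bigr\},\label{eq:T}\\
 T_{d,L}(r)&=\inf\bigl\{T_{\mu,L}(r):\ \mu\in\partial\E_d,\ |\mu|\le L\bigr\},
\end{align}
with $\inf\emptyset=\infty$. Both functions are lower semicontinuous. We write $\int_0T=\infty$ if $T$ is not integrable on any interval $(0,\eps)$, and $\int_0T<\infty$ otherwise.

\begin{theorem}\label{thm:main}
Let $\E\subset\R^n$ be an elliptic set.
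\begin{enumerate}
\item[(a)] If $\int_0T_{d,L}(r)\,dr=\infty$ for all $d$ and $L$, then $\E$ has interior estimates.
\item[(b)] If $\int_0T_{\mu,L}(r)\,dr<\infty$ for some $d$, $\mu\in\partial\E_d$ and $L$, then $\E$ does not have interior estimates. More precisely, for a constant matrix $A$, the equation $\lambda(D^2u+uI+A)\in\Sigma$ has smooth solutions $u_j$ on a fixed ball about $0\in\R^n$ with bounded $C^1$ norms and $|D^2u_j(0)|\to\infty$.
\end{enumerate}
\end{theorem}

For $\sigma_2$, for instance, the integrand is comparable to $1/r$. The two parts differ only by the infimum over bounded $\mu$ under the integral sign. In the following classes this makes no difference.

\begin{theorem}\label{thm:exact}
\leavevmode
\begin{enumerate}
\item[(i)] Let $2\le k\le n$, $\alpha_j\ge0$, $\alpha_k>0$ and $\alpha_1+\dots+\alpha_k=1$. The set
\[
 \Bigl\{\lambda\in\Gamma_k:\ \prod_{j=1}^k\Bigl(\frac{\sigma_j}{\sigma_{j-1}}\Bigr)^{\alpha_j}\ge1\Bigr\},
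 \qquad \Gamma_k=\{\sigma_1,\dots,\sigma_k>0\},
\]
has interior estimates if and only if either $\alpha_k>\frac12$, or $\alpha_k=\frac12$ and $\alpha_{k-1}>0$.

\item[(ii)] Let $h$ be a smooth concave function with $h'>0$ that maps an interval $(\lambda_*,\infty)$ onto $(-\infty,0)$. The set $\{\sum_ih(\lambda_i)\ge-1\}$ has interior estimates if and only if $\int^\infty|h(t)|\,dt=\infty$.

\item[(iii)] Let $1\le p\le n-1$, and suppose that $\E_{n-1}$ is the cone on which all sums of $p$ distinct coordinates are nonnegative. Then $\E$ has interior estimates if and only if $\int_0T_{\mu,L}=\infty$ for the single point $\mu=0\in\partial\E_p$ and all $L$.

\item[(iv)] Suppose that $\Sigma$ is smooth at infinity in the following sense. For all $d$ and $\mu\in\partial\E_d$ there is a $C^{1,\alpha}$ function $G(s,\nu)$ near $(0,\mu)\in\R^{n-d}\times\R^d$, with $\alpha>0$ and $\sum_iG_{\nu_i}>0$, such that for large $t_j$ and $\nu$ near $\mu$,
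\[
 (t_1,\dots,t_{n-d},\nu)\in\E\iff G(1/t_1,\dots,1/t_{n-d},\nu)\ge0 .
\]
Then $\E$ has interior estimates if and only if $G_{s_1}(0,\mu)\ne0$ for all $d$ and $\mu$.
\end{enumerate}
\end{theorem}

With $\alpha_{l+1}=\dots=\alpha_k=1/(k-l)$, part (i) is the threshold $k-l\le2$ of \cite{LW1,QY}, now on any Riemannian manifold and with variable data. By (ii), the equation $\sum_i\lambda_i^{-p}=1$, $p>0$, has interior estimates exactly when $p\le1$. Part (iii) covers every $f$ on $\Gamma_n$, on $\Gamma_2$ or on a $p$-convex cone that satisfies the condition $f(\lambda_1+R,\lambda_2,\dots,\lambda_n)\to\infty$ of \cite{CNS}. There is also a sufficient condition in terms of ellipticity alone.

\begin{corollary}\label{cor:elliptic}
Let $(a_i)$ be the inner normal of $\Sigma$, normalized by $\sum_ia_i=1$. Suppose that $a_i\ge\gamma(\lambda_i)$ whenever $\lambda\in\Sigma$ and $\lambda_i\ge1$, where $\gamma>0$ is continuous and $\int_1^\infty t\gamma(t)\,dt=\infty$. Then $\E$ has interior estimates.
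\end{corollary}

This applies to $\sum_i\arctan\lambda_i=\Theta$ with $(n-2)\pi/2\le\Theta<n\pi/2$, whose superlevel set is convex \cite{Yuan}.

\begin{remark}[Sharpness]
When $n=2$, the set $\partial\E_1$ has at most one point, so Theorem~\ref{thm:main} decides every elliptic set. When $n\ge3$, we do not know in general whether the uniformity in (a) can be dropped. The examples in (b) use a term of order zero. If the test fails by a power, the equation $\lambda(D^2u)\in\Sigma$ itself has singular solutions; see Proposition~\ref{prop:flat}.
\end{remark}

The proof draws on three earlier ideas.

\emph{Comparison functions as cutoffs.}
Chou--Wang \cite{CW} localize the Hessian by the gap between the solution and a comparison function. Mooney \cite{Mooney} applied this to the interior problem for convex solutions of $\sigma_2=1$. Li--Wu \cite{LW1} and Qiu--Yan \cite{QY} obtain the comparison function from an auxiliary Dirichlet problem. Our last step is a Riemannian version of the computation in \cite[Sections~6 and~7]{QY}.

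\emph{Subsolutions of the limiting equation.}
The projection $\E_{n-1}$ enters Trudinger's boundary estimate \cite{Tru}. Guan \cite{Guan} and Sz\'ekelyhidi \cite{Sz} proved global estimates on manifolds, assuming a strict subsolution of a limiting equation. We use their distinction between points where the linearized operator is uniformly elliptic and points where the subsolution gives a positive term. Here the subsolution has to be constructed. For $\sigma_2/\sigma_1$ on closed surfaces, Sroka \cite{Sroka} showed that the assumption is unnecessary.

\emph{Regularizations of the solution.}
Sup-convolutions and maximum principles in several points are standard in viscosity theory \cite{IL}. Optimizing a regularization over its radius, against a penalty, goes back to Kiselman and Demailly \cite{Dem}. For Hessian equations, Hung--Liu--Trudinger \cite{HLT} use a three-point maximum principle, and Jin--Liu--Zhang \cite{JLZ} use averages of the solution as test functions.

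\medskip
Theorem~\ref{thm:main}(a) is proved as follows. We seek a cutoff that is a strict subsolution of the linearized operator wherever that operator is nearly degenerate. It is built by induction on the number of small eigenvalues of the operator.

\medskip\noindent\textit{1. A sup-convolution in $n$ points.}
We maximize a sum of $n$ increments of $u$, tilted in $n$ orthogonal directions, minus a penalty $\Psi(r)$ on the total displacement $r$. The tilts force the displacements to have a definite component along every direction.

\medskip\noindent\textit{2. The choice of the penalty.}
If the resulting function is not a strict subsolution at a nearly degenerate point, then $\Psi''(r)\ge c\,T_{d,L}(Nr)-C$ there. Because the integral diverges, we can choose $\Psi$ to violate this inequality everywhere and still have a large total change of slope.

\medskip\noindent\textit{3. A maximum principle.}
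The last cutoff of the induction closes a Pogorelov estimate, which uses only the convexity and symmetry of $\E$.

\medskip
Section~\ref{sec:prelim} contains elementary facts. Sections~\ref{sec:cutoff} and~\ref{sec:penalty} construct the cutoff, and Sections~\ref{sec:jacobi} and~\ref{sec:completion} deduce the estimate. The counterexamples are in Section~\ref{sec:counter}, and Theorem~\ref{thm:exact} and Corollary~\ref{cor:elliptic} are proved in Section~\ref{sec:exact}.

\section{Preliminaries}\label{sec:prelim}

Inequalities between vectors are meant componentwise.

\begin{lemma}\label{lem:basic}
Let $\E$ be an elliptic set.
\begin{enumerate}
\item[(i)] If $\lambda\in\E$, $\lambda'\ge\lambda$ and $\lambda'\ne\lambda$, then $\lambda'$ is an interior point of $\E$. The function $\sum_i\lambda_i$ is bounded below on $\E$.
\item[(ii)] If a symmetric matrix has its eigenvalue vector in $\E$, then its diagonal in any orthonormal basis lies in $\E$.
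\item[(iii)] The set $\E_d$ is convex, symmetric, and stable under increasing the coordinates. No point of $\E$ projects to $\partial\E_d$. If $Z\subset\E_d$ is compact and $\eps>0$, there is $R>0$ such that $(R,\dots,R,\nu+\eps\one)\in\E$ for all $\nu\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\E$ is the intersection of its supporting half-spaces, whose normals have positive components. This gives the first claim of (i). The second follows by averaging $\lambda$ over permutations and using one of these half-spaces. By Schur's theorem, the diagonal of a symmetric matrix is a convex combination of permutations of its eigenvalue vector, which gives (ii). The first two claims of (iii) follow from (i). For the last, cover $Z$ by finitely many of the open sets $\{\nu:\nu+\eps\one>\nu'\}$, with $\nu'$ in the projection of $\E$.
\end{proof}

\begin{lemma}\label{lem:omega}
Assume the hypothesis of Theorem~\ref{thm:main}(a). For all $d$ and $L$ there is a smooth function $\omega$ on $(0,1]$ with
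\[
 0\le\omega(r)\le\min\{T_{d,L}(r),1/r\},\qquad \int_0^1\omega=\infty .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(i), $T_{d,2L}(r')\le T_{d,L}(r)$ for $r\le r'\le2r$. Let $r_j=2^{-j}$ and $\tau_j=\min\{T_{d,2L}(r_j),1/r_j\}$. If $\sum_jr_j\tau_j$ were finite, then $\tau_j=T_{d,2L}(r_j)$ for large $j$. We would have $T_{d,4L}\le\tau_j$ on $[r_j,r_{j-1}]$, contrary to the hypothesis. So the series diverges. Since $\min\{T_{d,L}(r),1/r\}\ge\tau_j$ on $[r_{j+1},r_j]$, we may take for $\omega$ a sum of bumps of height $\tau_j$ supported in these intervals.
\end{proof}

The next lemma contains the geometry needed for the cutoff. Vectors at $\exp_xh$ are identified with vectors at $x$ by parallel transport along $t\mapsto\exp_x(th)$.

\begin{lemma}\label{lem:exp}
Let $X,Z,h\in T_xM$ with $|X|,|Z|\le1$ and $|h|$ small. Let $h(s)$ be the parallel transport of $h+sZ$ along $x(s)=\exp_x(sX)$, and let $y(s)=\exp_{x(s)}h(s)$. Then, locally uniformly in $x$,
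\[
 \dot y(0)=X+Z+O(|h|^2),\qquad \nabla_s\dot y(0)=O(|h|).
\]
\end{lemma}

\begin{proof}
The field $J=\partial_s\exp_{x(s)}(th(s))$ is a Jacobi field in $t$. At $s=0$ it satisfies $J(0)=X$, $\nabla_tJ(0)=Z$ and $\nabla_t^2J=O(|h|^2|J|)$. This proves the first formula. Commuting derivatives shows that $J_1=\nabla_sJ$ satisfies $J_1(0)=0$, $\nabla_tJ_1(0)=O(|h|)$ and $\nabla_t^2J_1=O(|h|+|h|^2|J_1|)$, because every curvature term contains the velocity of the geodesic. This proves the second.
\end{proof}

From here through Section~\ref{sec:completion}, $\E$ satisfies the hypothesis of Theorem~\ref{thm:main}(a), and $u\in C^4(\Omega)$ solves \eqref{eq:main} with $|u|+|\nabla u|\le K$. A constant is \emph{controlled} if it depends only on $\E,g,\chi,\psi,K,\Omega'$ and $\Omega$. The letters $c,C$ denote positive controlled constants.

Fix $x_0\in\Omega'$ and put $\B=B_\varrho(x_0)$. The radius $\varrho\le1$ is controlled, and so small that $B_{3\varrho}(x_0)$ is a convex normal ball in $\Omega$, Lemma~\ref{lem:exp} holds for $x\in\overline\B$ and $|h|\le\varrho$, and $|d\exp_x|\le2$ there. Fix an orthonormal frame $E_1,\dots,E_n$ on $\overline\B$ with controlled derivatives.

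We regard $\chi$ and $\psi$ as functions of $x$ by substituting $u(x)$. They are then bounded in $C^1$, we have $\psi\ge c$, and their second derivatives are bounded by $C(1+|\nabla^2u|)$. Put $W=\nabla^2u+\chi$. By Lemma~\ref{lem:basic}(i),
\begin{equation}\label{eq:trace}
 \Delta u\ge-C .
\end{equation}

At each point $x$, choose an orthonormal eigenbasis $e_1,\dots,e_n$ of $W$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Let $(a_i)$ be the inner normal of $\Sigma$ at $\lambda/\psi$, with $\sum_ia_i=1$, and set
\[
 b=\frac1\psi\sum_ia_i\lambda_i,\qquad
 \LL\phi=\sum_ia_i\nabla^2\phi(e_i,e_i).
\]
By convexity,
\begin{equation}\label{eq:support0}
 \sum_ia_i\lambda_i'\ge b\qquad\text{for all }\lambda'\in\E .
\end{equation}
Taking for $\lambda'$ a fixed multiple of $\one$ gives $b\le C$. Taking transpositions of $\lambda/\psi$, and using symmetry when two eigenvalues agree, gives $a_1\le\dots\le a_n$. In particular $a_n\ge1/n$. By Lemma~\ref{lem:basic}(ii), for every $y\in\Omega$ and every orthonormal basis $(e_i')$ of $T_yM$,
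\begin{equation}\label{eq:support}
 \sum_ia_i(x)\,W_y(e_i',e_i')\ge b(x)\,\psi(y),
\end{equation}
with equality when $y=x$ and $e_i'=e_i$.

\section{A cutoff built from the solution}\label{sec:cutoff}

A \emph{lower barrier} for a function $\eta$ at $x$ is a $C^2$ function $\underline\eta\le\eta$ near $x$ with $\underline\eta(x)=\eta(x)$. Its gradient at $x$ is bounded by the Lipschitz constant of $\eta$.

\begin{definition}\label{def:cutoff}
Let $1\le m\le n$ and $0<\theta<1$. An \emph{$(m,\theta)$-cutoff} is a $\theta^{-1}$-Lipschitz function $\eta$ on $\overline\B$ such that
\[
 |\eta|\le\theta^{-1},\qquad \eta(x_0)\ge\theta,\qquad \eta\le-\theta\ \text{ on }\partial\B,
\]
and which has at each point of $\B$ a lower barrier satisfying, at that point,
\begin{equation}\label{eq:cutoff}
 \LL\underline\eta\ge
 \begin{cases}
 \theta(1+|b|)&\text{if }a_m\le\theta,\\
 \theta(1+|b|)-\theta^{-1}&\text{if }a_m>\theta.
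 \end{cases}
\end{equation}
\end{definition}

\begin{proposition}\label{prop:cutoff}
For each $m=1,\dots,n$ there is an $(m,\theta)$-cutoff with $\theta$ controlled.
\end{proposition}

The proof is by downward induction on $m$ and occupies this section and the next. For $m=n$, take
\[
 \eta=(K+1)\bigl(1-2\varrho^{-2}\dist(\cdot,x_0)^2\bigr)-u .
\]
Since $b\le C$, we have $\LL\eta\ge-b\psi-C\ge c|b|-C$. The first case of \eqref{eq:cutoff} does not occur if $\theta<1/n$. So $\eta$ is an $(n,\theta)$-cutoff for small $\theta$.

Now let $m<n$ and $d=n-m$, and let $\eta$ be an $(m+1,\theta)$-cutoff. Put $P=4\sqrt n\,K$ and $K_1=2\sqrt n\,P$. For $x\in\overline\B$ and $H=(h_1,\dots,h_n)\in(T_xM)^n$ with $|H|\le\varrho$, define
\[
 S(x,H)=\sum_{j=1}^n\Bigl[u(\exp_xh_j)-u(x)+P\langle h_j,E_j(x)\rangle\Bigr].
\]
We have $|\partial_{h_j}S-PE_j|\le2K$. Therefore
\begin{equation}\label{eq:S}
 |\partial_HS|\le K_1,\qquad |S|\le K_1|H|,\qquad
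 \sum_j\langle\partial_{h_j}S,e\rangle^2\ge\frac{P^2}4\quad\text{if }|e|=1 .
\end{equation}
The new cutoff will be
\begin{equation}\label{eq:zeta}
 \zeta(x)=\max_{\eps\le|H|\le r_0}\Bigl\{S(x,H)+\Lambda|H|\,\eta(x)-\Psi(|H|)\Bigr\}.
\end{equation}
Here $\Lambda\ge1$, $0<\eps<r_0\le\varrho$, and $\Psi$ is a smooth function on $[\eps,r_0]$ with
\begin{equation}\label{eq:Psi}
 \min\Psi=0,\qquad \Psi''(r)\le\frac1r,\qquad
 \Psi'(r_0)=-\Psi'(\eps)=K_1+\frac\Lambda\theta+1 .
\end{equation}
We choose $\Lambda$ at the end of this section and $r_0,\eps,\Psi$ at the end of the next. Until a parameter is chosen, the constants $c,C$ do not depend on it.

Fix $x\in\B$ and a maximizer $H$ in \eqref{eq:zeta}. Write $r=|H|$, $\xi=(\xi_1,\dots,\xi_n)=H/r$ and $y_j=\exp_xh_j$. Let $Y_j$ and $W_j$ be the parallel transports of $\nabla^2u(y_j)$ and $W(y_j)$ to $x$. We view them both as bilinear forms and as endomorphisms.

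\begin{lemma}\label{lem:max}
We have $\eps<r<r_0$, $|\Psi'(r)-\Lambda\eta(x)|\le K_1$ and $|Y_j|\le C/r$. Moreover,
\begin{gather}
 \sum_jY_j(\xi_j,\xi_j)\le\Psi''(r),\label{eq:radial}\\
 \sum_j\langle\xi_j,e\rangle^2\ge\frac1{16n}\qquad\text{for every unit vector }e\in T_xM.\label{eq:spread}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:S} and \eqref{eq:Psi}, the radial derivative of the expression in \eqref{eq:zeta} is positive on $|H|=\eps$ and negative on $|H|=r_0$. So the maximum is interior. With $\tau=\Psi'(r)-\Lambda\eta(x)$, the first and second order conditions are
\[
 \partial_HS=\tau\xi,\qquad
 \partial_H^2S\le\Psi''(r)\,\xi\otimes\xi+\frac\tau r\,(I-\xi\otimes\xi).
\]
The first, together with \eqref{eq:S}, gives $|\tau|\le K_1$ and \eqref{eq:spread}. The second, evaluated on $\xi$, is \eqref{eq:radial}, since the curves $s\mapsto\exp_x(s\xi_j)$ are geodesics. It also gives $\partial_H^2S\le(K_1/r)I$. By Lemma~\ref{lem:exp} with $X=0$, the eigenvalues of $Y_j$ are at most $C/r$. The lower bound follows from \eqref{eq:trace}.
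\end{proof}

By \eqref{eq:support}, the numbers
\[
 D_j=\sum_ia_iW_j(e_i,e_i)-b\,\psi(y_j)
\]
are nonnegative. Here and below, $a_i$, $b$ and $e_i$ are taken at $x$.

\begin{lemma}\label{lem:diff}
Let $\underline\eta$ be a lower barrier for $\eta$ at $x$. If $\Lambda\ge C$, then $\zeta$ has a lower barrier at $x$ with
\begin{equation}\label{eq:diff}
 \LL\underline\zeta\ge\mathcal D+\Lambda r\,\LL\underline\eta-C_1r(1+|b|),
 \qquad
 \mathcal D=\sum_jD_j+\frac r{\Lambda^2}\sum_{i,j}a_i|Y_je_i|^2 ,
\end{equation}
where $C_1$ is controlled and independent of $\Lambda,r_0,\eps,\Psi$.
\end{lemma}

\begin{proof}
Put $\delta=\Lambda^{-2}$. For $x'=\exp_xX$ near $x$, let $H(x')$ be the parallel transport of $(h_j+\delta rY_jX)_{j=1}^n$ to $x'$. Since $\eps<r<r_0$,
\[
 \underline\zeta(x')=S(x',H(x'))+\Lambda|H(x')|\,\underline\eta(x')-\Psi(|H(x')|)
\]
is a lower barrier. Fix a unit vector $X$ and differentiate twice along $\exp_x(sX)$ at $s=0$. Write $Z_j=\delta rY_jX$ and $Q^2=\sum_j|Y_jX|^2$. Then $|Z|=\delta rQ\le C\delta\le1$.

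By Lemma~\ref{lem:exp} and $|Y_j|\le C/r$, the terms $u(\exp h_j)$ contribute
\[
 \sum_jY_j(X+Z_j,X+Z_j)+O(r)
 \ge\sum_jY_j(X,X)+2\delta rQ^2-C\delta^2rQ^2-Cr .
\]
The terms $P\langle h_j,E_j\rangle$ contribute at least $-C\delta rQ-Cr$. The function $r(s)=|H+sZ|$ satisfies $|\dot r|\le|Z|$ and $0\le\ddot r\le|Z|^2/r$. So the last two terms of $\underline\zeta$ contribute
\begin{align*}
 &\Lambda r\,\nabla^2\underline\eta(X,X)+2\Lambda\dot r\,\langle\nabla\underline\eta,X\rangle
 +(\Lambda\eta-\Psi')\ddot r-\Psi''\dot r^2\\
 &\qquad\ge\Lambda r\,\nabla^2\underline\eta(X,X)-C\sqrt\delta\,rQ-C\delta^2rQ^2 .
\end{align*}
For small $\delta$, adding these and using Young's inequality gives
\[
 \nabla^2\underline\zeta(X,X)\ge\sum_j\bigl(Y_j-\nabla^2u(x)\bigr)(X,X)
 +\Lambda r\,\nabla^2\underline\eta(X,X)+\delta rQ^2-Cr .
\]
Take $X=e_i$, multiply by $a_i$ and sum. Since $\chi$ and $\psi$ are bounded in $C^1$,
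\[
 \sum_ia_i\bigl(Y_j-\nabla^2u(x)\bigr)(e_i,e_i)
 =D_j+b\bigl(\psi(y_j)-\psi(x)\bigr)+O(r)\ge D_j-Cr(1+|b|).
\]
This proves \eqref{eq:diff}.
\end{proof}

Now fix a controlled $\Lambda$ for which Lemma~\ref{lem:diff} holds and $\Lambda\theta\ge1+\max\{C_1,K_1\}$. By \eqref{eq:S}, the quantity $S+\Lambda|H|\eta$ is at least $|H|$ at $x_0$ and at most $-|H|$ on $\partial\B$. Since $\min\Psi=0$,
\begin{equation}\label{eq:separation}
 \zeta(x_0)\ge\eps,\qquad \zeta\le-\eps\ \text{ on }\partial\B .
\end{equation}
Call $(x,H)$ \emph{exceptional} if $a_{m+1}>\theta$ and $\mathcal D\le\Lambda r/\theta$. From \eqref{eq:diff}, and \eqref{eq:cutoff} for $\eta$,
\begin{equation}\label{eq:Lzeta}
 \LL\underline\zeta\ge
 \begin{cases}
 \eps(1+|b|)&\text{if $(x,H)$ is not exceptional},\\
 \eps(1+|b|)-\Lambda/\theta&\text{if it is}.
 \end{cases}
\end{equation}

\section{Degenerate points and the choice of the penalty}\label{sec:penalty}

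It remains to rule out exceptional points at which $a_m$ is small. At such a point the Hessians at $y_1,\dots,y_n$ are within $O(r)$ of a bounded part of the asymptotic cylinder, which forces them to be large.

\begin{lemma}\label{lem:exceptional}
There are controlled constants $N,L,C_2\ge1$, independent of $r_0,\eps,\Psi$, with the following property. If $Nr_0\le1$, there is $\kappa>0$, depending only on $\eps$ and the controlled data, such that every exceptional $(x,H)$ with $a_m\le\kappa$ satisfies
\begin{equation}\label{eq:key}
 \Psi''(r)\ge C_2^{-1}\,T_{d,L}(Nr)-C_2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $(x,H)$ is exceptional,
\begin{equation}\label{eq:tangential}
 D_j\le Cr,\qquad |Y_je_i|\le C\quad\text{for }i>m .
\end{equation}
Fix $j$. Put $V=W_j/\psi(y_j)$ and $\nu=(V(e_i,e_i))_{i>m}\in\R^d$. The eigenvalue vector of $V$ lies in $\E$, so $\nu\in\E_d$ by Lemma~\ref{lem:basic}(ii). Also $|\nu|\le C$ and $|V|\le C/r$. As $a_i\le\kappa$ for $i\le m$, the bound on $D_j$ gives
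\begin{equation}\label{eq:upper}
 \sum_{i>m}a_i\nu_i-b\le C_3r+C\kappa/\eps .
\end{equation}

\smallskip\noindent\textit{Step 1. The distance from $\nu$ to $\partial\E_d$.}
Let $N=n(C_3+2)+1$. We claim that, for small $\kappa$,
\begin{equation}\label{eq:outside}
 \nu-Nr\one\notin\E_d .
\end{equation}
Suppose not. This vector lies in a fixed bounded set, and $r\ge\eps$. By Lemma~\ref{lem:basic}(iii), there is $R$, depending only on $\eps$ and the data, such that $(R,\dots,R,\nu-(N-1)r\one)\in\E$. Since $\sum_{i>m}a_i\ge1/n$, \eqref{eq:support0} gives
\[
 \sum_{i>m}a_i\nu_i-b\ge(C_3+2)r-n\kappa R .
\]
This contradicts \eqref{eq:upper} if $\kappa(nR+C/\eps)\le\eps$, and we fix $\kappa$ accordingly. The segment from $\nu$ to $\nu-Nr\one$ therefore contains a point
\[
 \mu\in\partial\E_d,\qquad |\mu|\le C,\qquad \nu\le\mu+Nr\one .
\]

\smallskip\noindent\textit{Step 2. The degenerate directions.}
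Let $e$ be a unit vector in $\mathcal N=\operatorname{span}(e_1,\dots,e_m)$, and let $t=V(e,e)$. Complete $e$ to an orthonormal basis of $\mathcal N$. By Lemma~\ref{lem:basic}(i) and (ii),
\begin{equation}\label{eq:diag}
 (t,C/r,\dots,C/r,\nu)\in\E .
\end{equation}
Hence $\max\{t,0\}\ge T_{\mu,L}(Nr)\ge T_{d,L}(Nr)$ for a controlled $L$.

We also need a lower bound for $t$ when it is negative. Exchange $t$ in \eqref{eq:diag} with each entry of $\nu$ in turn, project, and average. This shows that $(1-\frac1d)\nu+\frac td\one\in\E_d$. If $t\le\min_i\nu_i-d$, this vector is at most $\nu-\one$, which contradicts \eqref{eq:outside} because $Nr\le1$. Thus $t\ge-C$, and so $t\ge T_{d,L}(Nr)-C$. We conclude that, for all $j$ and all unit vectors $e\in\mathcal N$,
\begin{equation}\label{eq:normal}
 Y_j(e,e)\ge c\,T_{d,L}(Nr)-C .
\end{equation}

\smallskip\noindent\textit{Step 3. The radial inequality.}
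Let $\xi_j'$ be the projection of $\xi_j$ onto $\mathcal N$. By \eqref{eq:radial}, \eqref{eq:tangential} and \eqref{eq:normal},
\[
 \Psi''(r)\ge\sum_jY_j(\xi_j',\xi_j')-C\ge c\,T_{d,L}(Nr)\sum_j|\xi_j'|^2-C .
\]
The last sum is at least $1/(16n)$, by \eqref{eq:spread} with $e=e_1$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:cutoff}]
Take $N,L,C_2$ from Lemma~\ref{lem:exceptional} and $\omega$ from Lemma~\ref{lem:omega}. Put $r_0=\min\{\varrho,1/N\}$ and prescribe
\[
 \Psi''(r)=C_2^{-1}\omega(Nr)-C_2-1 .
\]
Then $\Psi''\le1/r$, and $\int_\eps^{r_0}\Psi''\to\infty$ as $\eps\to0$. Choose $\eps$ so that this integral equals $2(K_1+\Lambda/\theta+1)$. The two constants of integration can then be chosen so that \eqref{eq:Psi} holds. Now $\eps$, $\Psi$ and $\kappa$ depend only on the controlled data.

With this choice, \eqref{eq:key} fails for every $r$. So there are no exceptional points with $a_m\le\kappa$. Writing the $h_j$ in the frame $(E_i)$ exhibits $\zeta$ as a maximum of functions with controlled size and Lipschitz constant. By \eqref{eq:separation} and \eqref{eq:Lzeta}, $\zeta$ is an $(m,\theta')$-cutoff for a controlled $\theta'$. This completes the induction.
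\end{proof}

\section{A Jacobi-type inequality on manifolds}\label{sec:jacobi}

The following lemma adapts \cite[Lemma~6.1]{QY} to \eqref{eq:main}. Subscripts on functions and tensors denote components and covariant derivatives in the basis $(e_i)$.

\begin{lemma}\label{lem:jacobi}
Let $\phi$ be a $C^2$ function with $e^\phi\ge\lambda_1$ near $x$ and $e^{\phi(x)}=\lambda_1(x)\ge1$. Let $\I=\{i>1:\lambda_i(x)\ge-\lambda_1(x)/2\}$. Then, at $x$,
\begin{equation}\label{eq:jacobi}
 \LL\phi\ge\frac14\sum_{i\in\I}a_i\phi_i^2-\sum_{i\notin\I}a_i\phi_i^2-C(1+|b|).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:trace}, $|\nabla^2u|\le C\lambda_1$ at $x$. The Ricci identities give
\[
 W_{1i,1}=W_{11,i}+O(1),\qquad W_{11,ii}=W_{ii,11}+O(\lambda_1).
\]
For $i>1$, transport $e_1$ parallel along the geodesic in the direction $e_i$. Then $e^\phi-W(e_1,e_1)$ has a minimum at $x$, so
\begin{equation}\label{eq:J1}
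 \lambda_1\phi_i=W_{11,i},\qquad \lambda_1(\phi_{ii}+\phi_i^2)\ge W_{ii,11}-C\lambda_1 .
\end{equation}
Along the geodesic in the direction $e_1$ we use a rotating frame. Given numbers $c_2,\dots,c_n$, let $J$ be the skew map with $Je_1=\sum_{i>1}c_ie_i$ and $Je_i=-c_ie_1$ for $i>1$. Let $e_i(s)$ be the parallel transport of $e^{sJ}e_i$, and put $w_i(s)=W(e_i(s),e_i(s))$. At $s=0$,
\begin{equation}\label{eq:J2}
 \lambda_1(\phi_{11}+\phi_1^2)\ge w_1'',\qquad
 w_i''=W_{ii,11}-4c_iW_{1i,1}+2c_i^2(\lambda_1-\lambda_i)\quad(i>1).
\end{equation}
By \eqref{eq:support}, $\sum_ia_iw_i''\ge b\psi_{11}\ge-C|b|\lambda_1$. Combining this with \eqref{eq:J1} and \eqref{eq:J2},
\[
 \lambda_1\sum_ia_i(\phi_{ii}+\phi_i^2)\ge
 \sum_{i>1}a_i\bigl[4c_iW_{1i,1}-2c_i^2(\lambda_1-\lambda_i)\bigr]-C\lambda_1(1+|b|).
\]
Take $c_i=\frac23\phi_i$ for $i\in\I$, and $c_i=0$ otherwise. For $i\in\I$ we have $\lambda_1-\lambda_i\le\frac32\lambda_1$, so the bracket is at least $\frac43\lambda_1\phi_i^2-C|\phi_i|\ge\frac54\lambda_1\phi_i^2-C$. Dividing by $\lambda_1$ gives \eqref{eq:jacobi}.
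\end{proof}

\section{Completion of the interior estimate}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $\eta$ be a $(1,\theta)$-cutoff from Proposition~\ref{prop:cutoff}, and put $v=|\nabla u|^2/2$. Differentiating \eqref{eq:support} once at its point of equality gives $\sum_ia_iW_{ii,j}=b\psi_j$. Hence
\begin{equation}\label{eq:v}
 \LL v\ge\frac12\sum_ia_i\lambda_i^2-C(1+|b|),\qquad v_i^2\le2K^2\lambda_i^2+C .
\end{equation}
Let $\gamma=1/(16K^2)$, let $\beta\ge8$ be a constant to be chosen, and consider
\[
 \Phi=\eta^\beta\lambda_1e^{\gamma v}\qquad\text{on }\{\eta\ge0\}\Subset\B .
\]
We may assume that $\Phi$ has a positive maximum at a point $x_*$ with $\lambda_1(x_*)\ge1$, since otherwise $\Phi\le\theta^{-\beta}e^{\gamma K^2}$. Let $\underline\eta$ be a lower barrier at $x_*$ satisfying \eqref{eq:cutoff}. Lemma~\ref{lem:jacobi} applies to
\[
 \phi=\log\Phi(x_*)-\beta\log\underline\eta-\gamma v .
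\]
Write $\eta_i$ for the derivatives of $\underline\eta$. At $x_*$,
\begin{equation}\label{eq:critical}
 \phi_i+\beta\frac{\eta_i}\eta+\gamma v_i=0,\qquad
 \LL\phi+\frac\beta\eta\LL\underline\eta-\frac\beta{\eta^2}\sum_ia_i\eta_i^2+\gamma\LL v=0 .
\end{equation}
For $i\in\I$, the first identity and $\beta\ge8$ give
\[
 \beta\frac{\eta_i^2}{\eta^2}=\frac{(\phi_i+\gamma v_i)^2}\beta\le\frac14\phi_i^2+\frac14\gamma^2v_i^2 .
\]
For $i\notin\I$ we have $|\lambda_i|\ge\lambda_1/2$. Since $|\eta_i|\le\theta^{-1}$,
\[
 \phi_i^2+\beta\frac{\eta_i^2}{\eta^2}\le3\beta^2\frac{\eta_i^2}{\eta^2}+2\gamma^2v_i^2
 \le\frac{12\beta^2\lambda_i^2}{(\theta\eta\lambda_1)^2}+2\gamma^2v_i^2 .
\]
Insert these bounds, \eqref{eq:jacobi} and \eqref{eq:v} into the second identity of \eqref{eq:critical}. As $\gamma/2-4\gamma^2K^2=\gamma/4$, we obtain
\begin{equation}\label{eq:final}
 0\ge\Bigl(\frac\gamma4-\frac{12\beta^2}{(\theta\eta\lambda_1)^2}\Bigr)\sum_ia_i\lambda_i^2
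 +\frac\beta\eta\LL\underline\eta-C_4(1+|b|),
\end{equation}
with $C_4$ independent of $\beta$. Fix $\beta\ge8$ with $\beta\theta^2>C_4$. Then $\beta\theta/\eta>C_4$.

If the first coefficient in \eqref{eq:final} is less than $\gamma/8$, then $\eta\lambda_1\le C$. Otherwise, \eqref{eq:cutoff} and \eqref{eq:final} exclude the case $a_1\le\theta$. In the remaining case they give
\[
 \frac\gamma8\,\theta\lambda_1^2\le\frac\beta{\theta\eta},
\]
and again $\eta\lambda_1\le C$. Thus $\Phi\le C$. Since $\eta(x_0)\ge\theta$, we get $\lambda_1(x_0)\le C$, and \eqref{eq:trace} gives $|\nabla^2u(x_0)|\le C$.
\end{proof}

\section{Counterexamples}\label{sec:counter}

Fix $d$ and $\mu\in\partial\E_d$, and let $m=n-d$. Write $x=(x',x'')\in\R^m\times\R^d$, $\rho=|x'|$ and $A=\diag(0,\dots,0,\mu)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $T=T_{\mu,L}$ be integrable near $0$. For $u=\varphi(\rho)$, the equation $\lambda(D^2u+uI+A)\in\Sigma$ becomes
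\begin{equation}\label{eq:ode}
 (\varphi'',q,\dots,q,\mu)+\varphi\one\in\Sigma,\qquad q=\varphi'/\rho,
\end{equation}
where $q$ is repeated $m-1$ times. By Lemma~\ref{lem:basic}, for each $s>0$ there is a unique number $t(s)$ with $(t(s),\dots,t(s),\mu)+s\one\in\Sigma$. The function $t$ is smooth and decreasing. It tends to $\infty$ as $s\to0$, because no point of $\E$ projects to $\mu$. Fix $s_0>0$ with $t(s_0)>0$ and $\int_0^{s_0}T<\infty$.

\smallskip\noindent\textit{Step 1. Local solutions.}
Let $0<s<s_0/4$. Under the substitution $u=s+\ell^2w(x'/\ell)$, the equation reads
\[
 (\lambda(D^2w),\mu)+(s+\ell^2w)\one\in\Sigma .
\]
For $\ell=0$ it is solved by $w_0=t(s)|x'|^2/2$, and its linearization at $w_0$ is a positive multiple of the Laplacian. For small $\ell$, the implicit function theorem gives a solution in the unit ball of $\R^m$ with boundary values $w_0$. It is radial by local uniqueness and smooth by Schauder theory. So \eqref{eq:ode} has a solution near $\rho=0$, smooth in $x'$, with $\eps=\varphi(0)\in(0,2s)$. Necessarily $\varphi''(0)=q(0)=t(\eps)$.

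\smallskip\noindent\textit{Step 2. Monotonicity.}
Continue $\varphi$ to the largest interval $(0,\rho_1)$ on which $\varphi'>0$ and $\varphi<s_0$. By \eqref{eq:ode} and Lemma~\ref{lem:basic}(i), $\varphi''\ge t(\varphi)$ where $q\le t(\varphi)$, and $\varphi''\le t(\varphi)$ where $q\ge t(\varphi)$. Since $\rho q'=\varphi''-q$, the function $q-t(\varphi)$ is increasing wherever it is negative. It vanishes at $0$, so it is nonnegative. Therefore $\varphi''\le t(\varphi)\le q$. It follows that $q$ is nonincreasing, and that
\[
 t(s_0)\le q\le t(\eps),\qquad \varphi\ge\tfrac12\rho^2q .
\]

\smallskip\noindent\textit{Step 3. Uniform bounds.}
Where $(\varphi')^2\ge2L$, we have $q\varphi\ge\frac12(\varphi')^2\ge L$, so $q\ge L/\varphi$. Comparing \eqref{eq:ode} with \eqref{eq:T} gives $\varphi''\le T(\varphi)$ there. Multiply by $2\varphi'$ and integrate from the last preceding point at which $(\varphi')^2=2L$. This yields
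\[
 (\varphi')^2\le K_0^2:=2L+2\int_0^{s_0}T\qquad\text{on }(0,\rho_1).
\]
For fixed $\eps$, $\varphi''$ is bounded above by $t(\eps)$, and below by Lemma~\ref{lem:basic}(i). Also $\varphi'\ge t(s_0)\rho>0$. Hence the solution continues until $\varphi$ reaches $s_0$, and $\rho_1\ge s_0/(2K_0)$. As $s\to0$, we obtain solutions on a fixed ball with $0<u<s_0$, $|Du|\le K_0$ and $|D^2u(0)|\ge t(\eps)\to\infty$.
\end{proof}

When the test fails by a power, the profile of Pogorelov \cite{Pog} and the barrier argument of Urbas \cite{Urbas} apply, and no lower order term is needed.

\begin{proposition}\label{prop:flat}
Suppose that $(t,\dots,t,\mu+t^{-1-\delta}\one)\in\E$ for some $\delta>0$ and all large $t$. Then $\lambda(D^2u)\in\Sigma$ has a continuous viscosity solution in a Euclidean ball that is not $C^{1,1}$ near the center.
\end{proposition}

\begin{proof}
Choose $1<\gamma<2$ with $\gamma<(2-\gamma)(1+\delta)$. Put $Q=\frac12Ax\cdot x$ and $w=Q+\rho^\gamma(1+|x''|^2)$. In a small ball, for $\rho>0$,
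\[
 D^2w\ge A+\diag\bigl(c\rho^{\gamma-2}I_m,\ \rho^\gamma I_d\bigr),
\]
so $\lambda(D^2w)\in\E$. No $C^2$ function touches $w$ from above on $\{\rho=0\}$. Thus $w$ is a viscosity subsolution. Let $u\ge w$ be the viscosity solution with boundary values $w$, which exists on a ball by \cite{HL}. For each $\eps>0$, the function $Q+\eps+R\rho^2$ lies above $w$ if $R$ is large. Its Hessian eigenvalues lie outside $\E$ by Lemma~\ref{lem:basic}(iii), so it also lies above $u$. Hence $u(0)=0$, while $u(x',0)\ge|x'|^\gamma$.
\end{proof}

\section{Necessary and sufficient conditions}\label{sec:exact}

We evaluate the test in the cases listed in the introduction. Throughout, $m=n-d$ and $r$ is small. Constants may depend on $\E$ and $L$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
(i) Write $q_j=\sigma_j/\sigma_{j-1}$ and $f=\prod_jq_j^{\alpha_j}$. We use standard facts; see \cite[Section~2]{QY}. On $\Gamma_k$ the functions $q_1\ge\dots\ge q_k>0$ are concave and elliptic, $\sum_i\partial_iq_k\le n$, and $q_k\to0$ at $\partial\Gamma_k$. So $\E=\{f\ge1\}$ is an elliptic set. If $(t,\nu)\in\Gamma_k$, then $\nu\in\Gamma_{k-1}$, and Newton's inequality $q_j(\nu)\le\frac{j-1}jq_{j-1}(\nu)$ gives, for $2\le j\le k$,
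\begin{equation}\label{eq:delete}
 q_j(t,\nu)=q_{j-1}(\nu)\,\frac{t+q_j(\nu)}{t+q_{j-1}(\nu)}
 \le q_{j-1}(\nu)\Bigl(1-\frac{q_{j-1}(\nu)}{j\,(t+q_{j-1}(\nu))}\Bigr).
\end{equation}
Let $j_0$ be the least index with $\alpha_{j_0}>0$. Sending $m$ coordinates to infinity shows that $\E_d=\R^d$ if $m\ge k$, and $\E_d=\overline\Gamma_{k-m}$ if $j_0\le m<k$. If $m<j_0$, then
\[
 \E_d=\{\nu\in\Gamma_{k-m}:\hat f(\nu)\ge1\},\qquad \hat f=\prod_{j\ge j_0}q_{j-m}^{\alpha_j}.
\]
Suppose that $\lambda=(t,L/r,\dots,L/r,\nu)\in\E$, where $\nu=\mu+r\one$, $\mu\in\partial\E_d$, $|\mu|\le L$ and $0\le t\le1/r$.

If $m<j_0$, then $\hat f(\mu)=1$, and $\mu$ stays in a compact subset of $\Gamma_{k-m}$. Using \eqref{eq:delete} to delete first the entries $L/r$ and then $t$, we get
\[
 1\le f(\lambda)\le\hat f(\nu)\Bigl(1-\frac c{1+t}\Bigr)\le(1+Cr)\Bigl(1-\frac c{1+t}\Bigr).
\]
Hence $1+t\ge c/r$.

If $j_0\le m<k$, then \eqref{eq:delete} gives
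\[
 q_k(\lambda)\le q_{k-m}(\nu)\le nr,\qquad
 q_{k-1}(\lambda)\le q_m(\lambda)\le q_1(t,\nu)\le C(1+t).
\]
Also $q_j(\lambda)\le C/r$ for all $j$. Therefore
\[
 1\le Cr^{2\alpha_k-1}\bigl(r(1+t)\bigr)^{\alpha_{k-1}} .
\]
If $\alpha_k>\frac12$, this is impossible for small $r$. If $\alpha_k=\frac12$ and $\alpha_{k-1}>0$, it gives $1+t\ge c/r$. In both cases $T_{d,L}(r)\ge c/r$ for all $d$, and Theorem~\ref{thm:main}(a) applies.

In the remaining cases $j_0\le k-1$, and we take $m=k-1$ and $\mu=0$. On the positive cone, $q_j$ is comparable to the $j$-th largest coordinate. So, for $r\le t\le L/r$,
\[
 f(t,L/r,\dots,L/r,r\one)\ge c(n)\,(L/r)^{1-\alpha_k-\alpha_{k-1}}\,t^{\alpha_{k-1}}\,r^{\alpha_k}.
\]
If $\alpha_k<\frac12$, this exceeds $1$ for $t=r^{\delta-1}$ with $\delta>0$ small. If $\alpha_k=\frac12$ and $\alpha_{k-1}=0$, it exceeds $1$ for $t=1$ and large $L$. Either way $T_{\mu,L}$ is integrable near $0$, and Theorem~\ref{thm:main}(b) applies.

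\smallskip
(ii) Here $\partial\E_d=\{\sum_{i\le d}h(\mu_i)=-1\}$. On its bounded subsets the $\mu_i$ stay in a compact subinterval of $(\lambda_*,\infty)$. So the condition in \eqref{eq:T} implies $|h(t)|\le Cr$, that is, $T_{d,L}(r)\ge h^{-1}(-Cr)$. When $d=n-1$, we also have $T_{\mu,L}(r)\le h^{-1}(-cr)$. By Fubini's theorem, $\int_0h^{-1}(-r)\,dr$ and $\int^\infty|h|$ diverge together.

\smallskip
(iii) For $d<p$ we have $\E_d=\R^d$. For $d\ge p$, a point $\mu$ lies in $\partial\E_d$ exactly when its $p$ smallest entries have sum zero. Let $|\mu|\le L$ and $r\le\frac12$. In the vector in \eqref{eq:T}, replace the $p$ smallest entries of $\mu+r\one$ by their mean $r$, and raise its other entries to $L/r$. The new vector is still in $\E$. Hence every $T_{d,L}$ is bounded below by the function $T_{\mu,L}$ of the point $\mu=0\in\partial\E_p$.

\smallskip
(iv) The function $G(0,\cdot)$ vanishes on $\partial\E_d$ near $\mu$, and $G_{s_1}(0,\mu)\le0$ by Lemma~\ref{lem:basic}(iii). Suppose $G_{s_1}(0,\mu)<0$. For $\mu'\in\partial\E_d$ near $\mu$ and all large $t$,
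\[
 G(1/t,r/L,\dots,r/L,\mu'+r\one)\le-c/t+Cr .
\]
Thus $T_{\mu',L}(r)\ge c/r$. If this holds near every $\mu$, compactness gives $T_{d,L}(r)\ge c/r$. Suppose instead that $G_{s_1}(0,\mu)=0$. With constants independent of $L$,
\[
 G(1/t,r/L,\dots,r/L,\mu+r\one)\ge cr-Cr/L-C(t^{-1}+r)^{1+\alpha}.
\]
This is positive for large $L$ and $t=r^{\delta-1}$, provided that $\delta>0$ and $(1-\delta)(1+\alpha)>1$. So $T_{\mu,L}$ is integrable near $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:elliptic}]
Suppose that the vector in \eqref{eq:T} lies in $\E$, with $t\ge1$. For $\tau\ge t$, define $s(\tau)$ by $(\tau,L/r,\dots,L/r,\mu+s(\tau)\one)\in\Sigma$. By Lemma~\ref{lem:basic}, $0<s(\tau)\le r$. Moreover,
\[
 s'(\tau)=-\frac{a_1}{\sum_{i>m}a_i}\le-\gamma(\tau).
\]
Hence $r\ge\Gamma_*(t):=\int_t^\infty\gamma$. It follows that $T_{d,L}(r)\ge t$ whenever $t\ge1$ and $r<\Gamma_*(t)$. By Fubini's theorem,
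\[
 \int_0^\eps T_{d,L}(r)\,dr\ge\int_1^\infty\min\{\Gamma_*(t),\eps\}\,dt=\infty,
\]
because $\Gamma_*$ is nonincreasing and $\int_1^\infty\Gamma_*=\int_1^\infty(t-1)\gamma(t)\,dt=\infty$. Theorem~\ref{thm:main}(a) applies.
\end{proof}

\end{document}
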